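\documentclass[twoside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{Int}}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title[Isotopy classes of area-minimizing submanifolds]{Isotopy classes of properly embedded, area-minimizing submanifolds of hyperbolic space}
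\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a handle principle at infinity for area-minimizing submanifolds of $\h^n$ of any dimension $k\ge2$ and any codimension, and we use it to determine their isotopy classes. A properly embedded submanifold is isotopic to an area-minimizing one if and only if it is ribbon, that is, it can be placed so that the distance from a point is a Morse function without local maxima. In codimension at least three this only excludes compact components. Every connected open $k$-manifold, orientable or not, has a proper area-minimizing embedding in $\h^{2k}$ whose ends have pairwise disjoint limit sets.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Anderson \cite{An} showed that every closed submanifold of the sphere at infinity of $\h^n$ bounds an area-minimizing variety. His solutions may be singular, and the method says nothing about their topology. It is therefore natural to reverse the problem, prescribing the topology and leaving the ideal boundary free.

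De Oliveira and Soret \cite{OS} did this for stable minimal surfaces of finite topology in $\h^3$, and they considered the isotopy type in special cases. Mart\'in and White \cite{MW}, settling a conjecture of Ros, proved that every connected, open, orientable surface has a proper area-minimizing embedding in $\h^3$ whose ends have disjoint limit sets. Coskunuzer obtained the corresponding existence theorems for constant mean curvature $0\le H<1$ in $\h^3$ \cite{Co1} and for area-minimizing surfaces in $\h^2\times\R$ \cite{Co2}.

These theorems realize abstract orientable surfaces in three-dimensional spaces. They do not say which embeddings occur, and they do not cover nonorientable surfaces or higher dimensions. The maximum principle gives one obstruction. Say that a properly embedded submanifold $M\subset\h^n$ is in {\em ribbon position} if the distance from some point $o\notin M$ restricts to a Morse function on $M$ without local maxima. Call $M$ {\em ribbon} if it is ambiently isotopic to a submanifold in ribbon position. Minimal submanifolds are ribbon. We prove that there is no other obstruction.

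\begin{theo}\label{A}
Let $2\le k<n$, and let $M$ be a smooth, properly embedded $k$-dimensional submanifold of $\h^n$ without boundary. The following are equivalent:
\begin{enumerate}[\rm (1)]
\item $M$ is ribbon;
\item $M$ is isotopic to a minimal submanifold;
\item $M$ is isotopic to a smooth area-minimizing submanifold $N$.
\end{enumerate}
Moreover, if $M$ is connected and in ribbon position, and its ends have pairwise disjoint limit sets, then $N$ can be chosen so that its ends have pairwise disjoint limit sets.
\end{theo}

Here $M$ may be nonorientable and may have infinite topology. As in \cite{MW}, ``area-minimizing'' means minimizing mod $2$. For orientable submanifolds this implies minimizing among integral currents. Theorem~\ref{A} contains the theorem of Mart\'in and White: to put an orientable surface in ribbon position in $\h^3$ with disjoint limit sets, one draws the bands of a simple exhaustion \cite[\S2.1]{MW} in nested families of disjoint disks.

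In high codimension the obstruction disappears.

\begin{theo}\label{B}
If $k\ge2$ and $n-k\ge3$, every properly embedded $k$-dimensional submanifold of $\h^n$ without compact components is isotopic to an area-minimizing submanifold. This fails for every $k\ge2$ when $n-k$ is $1$ or $2$.
\end{theo}

\begin{theo}\label{C}
Every connected open manifold of dimension $k\ge2$ can be properly embedded in $\h^{2k}$ as an area-minimizing submanifold whose ends have pairwise disjoint limit sets. When $k$ is a power of $2$, the dimension $2k$ cannot be lowered.
\end{theo}

In particular, every nonorientable open surface occurs in $\h^4$. The main tool is the following result, stated precisely as Theorem~\ref{handle}.

\begin{theo}[\bf Handle principle at infinity]
Let $\Gamma\subset\partial\h^n$ be a closed $(k-1)$-dimensional submanifold. Let $\Gamma_m$ be obtained from $\Gamma$ by an embedded surgery along a disk of dimension at most $k-1$, using suitably shaped tubes whose widths tend to $0$. Then the minimizers spanning $\Gamma_m$ subconverge to minimizers spanning $\Gamma$. For large $m$, outside a fixed ball, each of them is smooth and has the isotopy type of the trace of the surgery.
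\end{theo}

The plan of attaching thin pieces at infinity and studying them by blowing up is that of the bridge principle in \cite{MW}. We depart from it in three ways. Our tubes open so slowly that every blow-up is bounded by a convex cylinder or a convex cone. All these models are transverse to a single vector field, and this determines the isotopy class. Finally, we work with the compact set of all minimizers with a given boundary, so that no uniqueness or stability hypothesis is needed. Correspondingly, we do not claim that $N$ is uniquely area-minimizing.

The link between ribbons and minimal surfaces is due to Hass \cite{Ha}, who showed that a knot is ribbon exactly when it is isotopic to the boundary of an embedded minimal disk in the Euclidean $4$-ball. Tanaka \cite{Ta} obtained strictly stable disks there. By Remark~\ref{finite}, every ribbon knot type is the ideal boundary of an embedded area-minimizing disk in $\h^4$.

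\section{Preliminaries}

Throughout, $2\le k<n$ and $S=\partial\h^n$. Fix $o\in\h^n$. Let $r$ be the distance from $o$, let $\xi$ be the radial projection to $S$, and call $z=2e^{-r}$ the {\em height}. Then $\overline{\h^n}\setminus\{o\}=S\times[0,2)$, and the hyperbolic metric is
\[
 z^{-2}\bigl(dz^2+(1-z^2/4)^2g_S\bigr).
\]
A set {\em lies over} $G\subset S$ if $\xi$ maps it into $G$. Distances and slopes near $S$ are measured in the product metric.

If $p_i=(\xi_i,z_i)$ and $z_i\to0$, to {\em blow up at} $p_i$ is to apply isometries onto the upper half-space $\R^{n-1}\times(0,\infty)$ that take $p_i$ to $(0,1)$ and $\xi_i$ to $0$. Let $y$ be a chart of $S$ at $\lim\xi_i$. Along a subsequence, the functions $(y-y(\xi_i))/z_i$ and $z/z_i$ converge, smoothly on compact subsets of the closed half-space, to linear coordinates on $\R^{n-1}$ and to the last coordinate.

\subsection{Ribbon submanifolds}
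Isotopy means smooth ambient isotopy. Every orientation-preserving diffeomorphism of $\h^n\cong\R^n$ is isotopic to the identity. We use the isotopy extension theorem for compact submanifolds and the uniqueness of collars \cite[Chapter 8]{Hi2}, also for pairs.

\begin{proposition}\label{necessary}
A properly embedded minimal submanifold $M\subset\h^n$ is in ribbon position.
\end{proposition}

\begin{proof}
In the hyperboloid model $\cosh r$ is a linear function, so by Sard's theorem it is Morse on $M$ for almost every $o$. Also $\Delta_M\cosh r=k\cosh r>0$.
\end{proof}

\subsection{Limit sets}
The limit set $L(X)$ of a closed set $X\subset\h^n$ is $\overline X\cap S$. The limit set of an end is the intersection of the limit sets of its closed neighborhoods.

\section{Area-minimizing submanifolds}

\begin{definition}
A {\bf minimizer} is a locally rectifiable $k$-chain mod $2$ in $\h^n$, without boundary, whose mass in a ball cannot be decreased by adding a cycle supported in that ball. A properly embedded submanifold is {\bf area-minimizing} if it is a minimizer. We write $L(T)=L(\spt T)$, and $\MM$ for the set of all minimizers, including $0$, with the local flat topology.
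\end{definition}

The facts in this section are essentially known. See \cite{Fe,Fl} for chains mod $2$, and \cite{HL,Li,JX} for finer results on regularity at infinity. We include proofs because we need the statements to be uniform in the minimizer.

\begin{theorem}[Compactness Theorem]\label{compact}
The space $\MM$ is compact and metrizable. If $T_i\to T$ in $\MM$, the supports converge locally in the Hausdorff sense, and the convergence is smooth, with multiplicity one, near every regular point of $T$.
\end{theorem}

\begin{proof}
Given a uniform bound on the mass in unit balls, this is the standard compactness theorem, combined with the monotonicity formula and Allard's theorem \cite{Al}. To obtain the bound, let $\mu(t)$ be the mass of $T$ in $B(p,t)$, and use normal coordinates at $p$. For almost every $t\in(1,2)$, the slice of $T$ at radius $t$ is a cycle of mass at most $\mu'(t)$. By the deformation theorem, it differs from a cycle in the cubical grid of mesh $\delta\le1$ by the boundary of a chain of mass at most $C\delta\mu'(t)$. The grid cycle bounds a sum of $k$-cells in a fixed cube. There are at most $C\delta^{-n}$ such cells, and their coefficients are $0$ or $1$. Thus $\mu\le C(\delta\mu'+\delta^{k-n})$.

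Taking $\delta=(1+\mu')^{-1/(n-k+1)}$ gives $\mu\le C(1+\mu')^\theta$, where $\theta=\frac{n-k}{n-k+1}<1$. If $\mu(1)$ is large, then $\mu'\ge c\mu^{1/\theta}$ on $(1,2)$, and integration gives $\mu(1)^{1-1/\theta}\ge c(1/\theta-1)$. This bounds $\mu(1)$.
\end{proof}

\begin{proposition}[Convex Hull Property]\label{hull}
The support of a minimizer, or of any stationary varifold in $\h^n$, lies in the convex hull of its limit set.
\end{proposition}

\begin{proof}
The support meets a closed half-space whose ideal boundary misses the limit set in a compact set. Apply the maximum principle \cite{Wh} to the strictly convex hypersurfaces equidistant from the bounding hyperplane.
\end{proof}

In particular, $L(T)$ has at least two points if $T\neq0$. If points of $\spt T_i$ converge to $q\in S$, then $\dist(q,L(T_i))\to0$. If $T_i\to T$, then $L(T)\subset\limsup L(T_i)$.

Let $C\subset S\setminus L(T)$ be a smooth sphere of dimension $n-k-1$. The {\em linking number} $\lk(T,C)$ is the mod $2$ intersection number of $T$ with a geodesic cone over $C$. It depends only on the reduced mod $2$ homology class of $C$ in $S\setminus L(T)$. It is preserved in the limit if $T_i\to T$, $C_i\to C$ smoothly, and the sets $L(T_i)$ avoid a fixed neighborhood of $C$. Indeed, by Proposition~\ref{hull} all the intersections then lie in a fixed compact set.

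A {\em meridian} of a $(k-1)$-dimensional submanifold $\Gamma\subset S$ is the boundary of a small transverse disk. We say that $T$ {\em spans $\Gamma$ in} an open set $O\subset S$ if $L(T)\cap O\subset\Gamma$ and $T$ has linking number $1$ with the meridians of $\Gamma\cap O$. For closed $\Gamma$, let $\Sp(\Gamma)$ be the set of minimizers that span $\Gamma$ in $S$. Meridians generate the relevant homology of $S\setminus\Gamma$, so $\lk(T,C)=\lk(\Gamma,C)$ for $T\in\Sp(\Gamma)$.

\begin{lemma}\label{flat}
In the half-space model, suppose that $T\ne0$ and $L(T)\subset A\cup\{\infty\}$, where $A$ is an affine subspace of dimension at most $k-1$. Then $\dim A=k-1$ and $T=A\times(0,\infty)$. In particular, $T$ links the meridians of $A$.
\end{lemma}

\begin{proof}
By Proposition~\ref{hull}, $\spt T\subset A\times(0,\infty)$. Apply the constancy theorem.
\end{proof}

The {\em graph} of a normal field $u(p,z)$, $p\in\Gamma$, is the set of points $(\exp_pu(p,z),z)$.

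\begin{theorem}[Boundary Regularity Theorem]\label{boundary}
Let $\Gamma$ be a properly embedded submanifold of an open set $O\subset S$, and let $T$ be a minimizer with $L(T)\cap O\subset\Gamma$.
\begin{enumerate}[\rm (1)]
\item If $\dim\Gamma<k-1$, or if $\dim\Gamma=k-1$ and $T$ has linking number $0$ with the meridians, then $L(T)\cap O=\emptyset$.
\item Suppose that $\dim\Gamma=k-1$ and $T$ spans $\Gamma$ in $O$. Given a compact set $O'\subset O$ and $\eps>0$, there is $b>0$, independent of $T$, such that $T$ coincides in $O'\times(0,b]$ with the graph of a smooth normal field $u$ satisfying $|u|\le\eps z$ and $|\nabla u|\le\eps$.
\end{enumerate}
\end{theorem}

\begin{proof}
Blow up a sequence $T_i$ of such minimizers at points $p_i$ over a compact subset of $O$. The rescaled copies of $\Gamma$ either disappear or converge smoothly to an affine subspace $A$. If they disappear, the limit of the $T_i$ is $0$. Otherwise, Lemma~\ref{flat} and the continuity of linking numbers show that the limit is $0$ in case (1) and $A\times(0,\infty)$ in case (2).

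If $p_i\in\spt T_i$, the limit is not $0$. This proves (1), and shows in case (2) that the support is within distance $o(z)$ of $\Gamma\times\{z\}$. Taking instead $p_i\in\Gamma\times(0,1)$, we obtain the graphs from the smooth convergence in Theorem~\ref{compact}.
\end{proof}

\begin{theorem}[Existence Theorem \cite{An,Li}]\label{existence}
For every closed $(k-1)$-dimensional submanifold $\Gamma\subset S$, the set $\Sp(\Gamma)$ is nonempty and compact.
\end{theorem}

\begin{proof}
Let $T_b$ have least mass among chains with boundary $\Gamma\times\{b\}$. It lies in the convex hull of its boundary, and the mass bound above holds away from that boundary. So as $b\to0$ a subsequence converges to a minimizer $T$ with $L(T)\subset\Gamma$. A meridian bounds a disk in $\overline{\h^n}$ that misses $\Gamma\times[0,b]$ for small $b$, and $T_b$ has odd intersection number with this disk. Hence $T\in\Sp(\Gamma)$. The set $\Sp(\Gamma)$ is closed by the continuity of linking numbers.
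\end{proof}

To keep track of isotopy classes, we equip each closed $\Gamma\subset S$ with a tubular neighborhood and a cutoff function $\beta$ on it, equal to $1$ near $\Gamma$. A normal field $u$ of small sup norm defines a diffeomorphism $\tau_u$ of $S$, given in the normal fibers by $w\mapsto w+\beta(w)u$. Suppose that $T$ is smooth near $S\times\{a\}$ and meets it transversely in $\tau_u(\Gamma)\times\{a\}$. Then we say that $T$ is {\em a graph over $\Gamma$ at height $a$}, and we write $\tau_{T,a}=\tau_u$.

\begin{definition}\label{realize}
Let $W\subset S\times[0,1]$ be a compact submanifold with boundary $(\Gamma\times\{1\})\cup(\Gamma'\times\{0\})$. A minimizer $T$ {\bf realizes $W$ in the shell} $S\times[b,a]$ if
\begin{enumerate}
\item $T$ is smooth near the shell, and is a graph over $\Gamma$ at height $a$ and over $\Gamma'$ at height $b$;
\item there is a diffeomorphism from $S\times[0,1]$ to the shell that carries $W$ to the part of $T$ in the shell and restricts to $\tau_{T,a}$ and $\tau_{T,b}$ on the two boundary spheres.
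\end{enumerate}
\end{definition}

This is an open condition in $\MM$. Indeed, a nearby minimizer is smoothly close to $T$ near the shell. Near the boundary spheres we can carry $T$ to it by the maps $\tau_{u'}\tau_u^{-1}$, level by level, and then we can correct the interior by a diffeomorphism close to the identity.

\section{Minimal cylinders and cones}

In this section we study the blow-ups that will arise near a handle. We use the half-space model, with last coordinate $z$. Let $\R^k\subset\R^{n-1}$ be an affine subspace, and put $\h^{k+1}=\R^k\times(0,\infty)$. The use of dilations below follows the treatment of star-shaped boundaries in \cite{HL} and of skillets in \cite{MW}.

\begin{theorem}\label{model}
Let $\Omega\subset\R^k$ be nonempty, open and convex, and let $T\ne0$ be a minimizer with $L(T)\subset\partial\Omega\cup\{\infty\}$. Suppose that either
\begin{enumerate}[\rm (a)]
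\item $\Omega=\R^j\times\Omega'$, with $0\le j<k$ and $\Omega'$ bounded, and $z$ is bounded on $\spt T$; or
\item $\Omega$ is a cone different from $\R^k$.
\end{enumerate}
Then $T$ is a smooth hypersurface of $\h^{k+1}$, it is contained in $\overline\Omega\times(0,\infty)$, and none of its Euclidean tangent planes meets $\Omega$.
\end{theorem}

\begin{proof}
The inclusion follows from Proposition~\ref{hull}. Thus $T$ has codimension one in $\h^{k+1}$. It has two {\em sides}, which are open sets of locally least perimeter with topological boundary $\spt T$. We shall use Simon's maximum principle \cite{Si}: if two such sets are nested and their boundaries meet, then the boundaries have a component in common.

\begin{claim}\label{star}
There is a side $E$ of $T$ whose closure in $\h^{k+1}$ is mapped into itself by all the contractions $p\mapsto q+\lambda(p-q)$ with $q\in\Omega$ and $0<\lambda<1$.
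\end{claim}

Suppose first that (a) holds, with $z\le h$ on $\spt T$. Put the origin at $q$. Let $\mathcal C$ be the set of minimizers with limit set in $\partial\Omega\cup\{\infty\}$ and support in $\{z\le h\}$. It is compact and invariant under translations along $\R^j$. By Proposition~\ref{hull}, the Euclidean distance to $\R^j$ lies between two fixed positive constants on all these supports. Hence
\[
 \lambda_*=\sup\{\lambda:\ \spt T_1\cap\lambda\spt T_2\ne\emptyset\text{ for some }T_1,T_2\in\mathcal C\}
\]
is finite.

Suppose that $\lambda_*>1$. Take a maximizing sequence, and translate the two minimizers along $\R^j$ so that the intersection points converge. The limit point does not lie in $\{z=0\}$, because $\partial\Omega\cap\lambda_*\partial\Omega=\emptyset$. So the supremum is attained by some $T_1,T_2\in\mathcal C$. Let $E_1$ be the side of $T_1$ that misses $\{z>h\}$, and let $E_2$ be the side of $T_2$ that contains the points near $0$. If $p\in E_1$, then $tp\in\spt T_1$ for some $t>1$. By the definition of $\lambda_*$, the segment from $0$ to $p/\lambda_*$ misses $\spt T_2$. Thus $E_1\subset\lambda_*E_2$. By Simon's principle, $\spt T_1$ and $\lambda_*\spt T_2$ have a common component. Its limit set lies in $\{\infty\}$, which contradicts Proposition~\ref{hull}.

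Therefore $\lambda_*=1$, and each ray from $q$ meets $\spt T$ at most once. The side $E$ of $T$ that misses $\{z>h\}$ meets each ray in a bounded open set, which must be empty or an initial segment. This proves the claim in case (a).

In case (b), put the origin at a vertex. The connected set $-\Omega$ misses $L(T)$, so the points near it lie on one side of $T$. Let $E$ be the other side. Fix $q\in\Omega$ and $t>0$, and invert in a sphere centered at $-tq$. The cone $\Omega$ is an intersection of open half-spaces whose closures miss $-tq$. Its image is therefore an intersection of balls, and so is bounded and convex. By case (a) with $j=0$, the set $\overline E$ is mapped into itself by the hyperbolic translations toward $q$ along the geodesic from $-tq$ to $q$. As $t\to\infty$, the translation of length $-\log\lambda$ converges to $p\mapsto q+\lambda(p-q)$. This proves Claim~\ref{star}.

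\smallskip
For $p\in\overline E$, the open segments from $p$ to the points of $\Omega$ fill an open subset of $\overline E$, and so lie in $E$. If $p\in\spt T$, it follows that the prolongations of these segments beyond $p$ miss $\overline E$. This two-sided cone condition is locally uniform, so $\spt T$ is locally a Lipschitz graph. By the De Giorgi--Nash theorem it is smooth. Its tangent plane at $p$ misses the open cone over $\Omega$, and hence misses $\Omega$.
\end{proof}

\section{Handle principle at infinity}

Let $\Gamma\subset S$ be a closed, possibly empty, $(k-1)$-dimensional submanifold, and let $0\le j\le k-1$. A {\bf $j$-handle} on $\Gamma$ is a chart
\[
 (s,x,v)\in\R^j\times\R^{k-j}\times\R^{n-1-k}
\]
of $S$, defined near the box $Q=\{|s|\le2,\ |x|\le1,\ |v|\le1\}$, in which $\Gamma=\{|s|=1,\ v=0\}$. Its {\em core} is $K=\{|s|\le1,\ x=0,\ v=0\}$. When $j=0$, the box misses $\Gamma$ and $K$ is a point. On $Q\times[0,1]$ we put $\rho=(|x|^2+z^2)^{1/2}$.

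Call a smooth function $f(x,z)\le1$ {\em admissible} if
\begin{itemize}
\item $f=1$ when $|x|$ is near $1$ and when $z=1$;
\item $f(0,0)<0$;
\item $(x\cdot\partial_x+z\partial_z)f>0$ wherever $f<1$ and $\rho\ne0$.
\end{itemize}
The corresponding {\bf trace} of the handle is the subset of $S\times[0,1]$ that equals $\{|s|^2=f(x,z),\ v=0\}$ over $Q$ and $\Gamma\times[0,1]$ elsewhere. It is a smooth submanifold, transverse to the boundary. Admissible functions form a convex set. Hence any two traces are related by an ambient isotopy that is supported over $Q$ and fixes $S\times\{1\}$.

We now choose thin traces. For $m\ge2$, take a continuous nonincreasing function $\alpha_m:(0,\infty)\to[0,\pi/2]$ that equals $\pi/2$ exactly on some interval $(0,w_m]$ and vanishes exactly on $[1/m,\infty)$. We require that it be smooth on $(w_m,\infty)$, with $t|\alpha_m'(t)|\le1/m$. For $t>w_m$ put $h_m(t)=\int_t^\infty\tan\alpha_m$. Then
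\begin{equation}\label{slow}
 |\alpha_m(\lambda t)-\alpha_m(t)|\le\frac{|\log\lambda|}{m},\qquad h_m(t)\le\frac{\tan\alpha_m(t)}{m}.
\end{equation}
The first inequality implies that $h_m(t)\to\infty$ as $t\downarrow w_m$. Let $W_m$ be the trace given over $Q$ by
\[
 1-|s|^2=h_m(\rho),\qquad v=0.
\]
(An admissible function for it is obtained by modifying $1-h_m(\rho)$ where this is less than $-1$.) Let $\Gamma_m=W_m\cap\{z=0\}$.

\begin{theorem}[Handle Theorem]\label{handle}
Let $G\subset S$ be an open set containing $\Gamma\cup K$.
\begin{enumerate}[\rm (1)]
\item Every neighborhood of $\Sp(\Gamma)$ in $\MM$ contains $\Sp(\Gamma_m)$ for all large $m$.
\item Choose $a>0$ sufficiently small, then $m$ sufficiently large, and then $b>0$ sufficiently small. Then every $T\in\Sp(\Gamma_m)$ is smooth in $\{z\le a\}$, lies over $G$ there, and realizes $W_m$ in $S\times[b,a]$.
\end{enumerate}
\end{theorem}

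\begin{proof}
We begin with a parity statement, which is needed only when $j=k-1$. In that case $x$ is a real variable, and for $T\in\Sp(\Gamma_m)$,
\begin{equation}\label{parity}
 \lk(T,C)=0\quad\text{if } C=\{s=s_0,\ x^2+|v|^2=R^2\}\subset Q\setminus\Gamma_m.
\end{equation}
Indeed, the disk in $\{s=s_0\}$ bounded by $C$ either misses $\Gamma_m$ or meets it transversely in two points, interchanged by $x\mapsto-x$.

Suppose that $T_m\in\Sp(\Gamma_m)$ and that a subsequence converges to $T$. Then $L(T)\subset\Gamma\cup K$. By \eqref{parity} and Theorem~\ref{boundary}(1), $L(T)$ misses $K\setminus\Gamma$. Every component of $\Gamma$ has meridians away from $K$, and $T$ links them because the $T_m$ do. Thus $T\in\Sp(\Gamma)$. Since $\MM$ is compact, this proves (1).

For (2), consider the vector field
\[
 V=-s\cdot\partial_s+\rho^{-1}(x\cdot\partial_x+z\partial_z)
\]
on $(Q\times[0,1])\setminus\{\rho=0\}$. Let $\PP$ be the field of $(n-k)$-planes spanned by $V$ and the $v$-directions. The trace $W_m$ is transverse to $\PP$, because on it
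\[
 V\bigl(1-|s|^2-h_m(\rho)\bigr)=2|s|^2+\tan\alpha_m(\rho)>0.
\]
The key step is that the minimizers are also transverse to $\PP$.

\begin{claim}\label{transverse}
There are $a_0>0$ and $m_0$ with the following property. If $m\ge m_0$ and $T\in\Sp(\Gamma_m)$, then every point of $\spt T$ in $Q\times(0,a_0]$ is a regular point at which $T$ is transverse to $\PP$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{transverse}]
Otherwise, along a sequence $m\to\infty$, the conclusion fails for some $T_m\in\Sp(\Gamma_m)$ at points $p_m=(s_m,x_m,v_m,z_m)$ with $z_m\to0$. We pass to subsequences without comment. Blow up at $p_m$. The $T_m$ converge to a minimizer $T'$ whose support contains the limit $p'$ of the $p_m$. The rescaled $\Gamma_m$ converge to a closed set $\Lambda\subset\R^{n-1}$, and $L(T')\subset\Lambda\cup\{\infty\}$. Since $T'\ne0$, the set $\Lambda$ is nonempty. So $v_m=O(z_m)$, and $s_m\to s_\infty$ with $|s_\infty|\le1$.

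Use the coordinates $s'=(s-s_m)/z_m$, $v'=v/z_m$ and $z'=z/z_m$, and let $V'=\lim V(p_m)$. By Theorem~\ref{compact}, we reach a contradiction if we show that $T'$ is a smooth hypersurface of $\{v'=0\}$ and that $V'$ is not tangent to it at $p'$.

\smallskip
\noindent{\bf Case 1.} {\em $|x_m|/z_m\to\infty$.}

Put $x'=(x-x_m)/z_m$. By \eqref{slow}, $\alpha_m(|x|)$ converges to a constant $\alpha$, uniformly for bounded $x'$. Likewise $x/|x|$ converges to a unit vector $e$. If $\alpha<\pi/2$, the second inequality in \eqref{slow} gives $|s_\infty|=1$. So a conormal of $\Gamma_m$ in $\{v=0\}$ converges locally uniformly to the nonzero covector
\[
 \eta=-2\cos\alpha\;s_\infty\cdot ds'+\sin\alpha\;e\cdot dx'.
\]
In a bounded rescaled region there is only one sheet. Indeed, $\Gamma_m$ meets at most once each line in the direction $e$ if $\alpha=\pi/2$, and each line in the direction $s_\infty$ if $\alpha<\pi/2$. Hence $\Lambda$ is a hyperplane of $\{v'=0\}$ with conormal $\eta$. By Lemma~\ref{flat}, $T'=\Lambda\times(0,\infty)$. The $s'$- and $x'$-components of $V'$ are $-s_\infty$ and $e$, so
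\[
 \eta(V')=2|s_\infty|^2\cos\alpha+\sin\alpha>0.
\]

\noindent{\bf Case 2.} {\em $|x_m|/z_m$ is bounded.}

Put $x'=x/z_m$, and let $A=\{x'=0,\ v'=0\}\subset\R^{n-1}$. By \eqref{slow}, $\alpha_m(z_mt)$ converges to a constant $\alpha$, locally uniformly in $t>0$. We first find a convex set $\Omega\subset\{v'=0\}$, possibly empty, such that $\Lambda\subset\partial\Omega\cup A$.

Suppose that $\alpha=\pi/2$. Take two points of $\Gamma_m$ in a bounded rescaled region, with $|x|=t_1$ and $|x|=t_2$, where $t_1<t_2$. The values of $|s|^2$ at these points differ by $O(z_m)$, so
\[
 (t_2-t_1)\tan\alpha_m(t_2)\le h_m(t_1)-h_m(t_2)=O(z_m).
\]
Thus $t_2-t_1=o(z_m)$, and $\Lambda\subset\{|x'|=R_0,\ v'=0\}$ for some $R_0\ge0$. We take
\begin{equation}\label{cylinder}
 \Omega=\{|x'|<R_0\}.
\end{equation}

Suppose that $\alpha<\pi/2$, and put $c_m=(1-|s_m|^2-h_m(z_m))/z_m$. Locally uniformly in $\{x'\ne0\}$, the equation of $\Gamma_m$ reads
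\[
 c_m-2s_\infty\cdot s'=(1-|x'|)\tan\alpha+o(1).
\]
If $|c_m|\to\infty$, then $\Lambda\subset A$, and we take $\Omega=\emptyset$. If $c_m\to c$, then $|s_\infty|=1$, because $h_m(z_m)\to0$ by \eqref{slow}. We then take the convex cone
\begin{equation}\label{cone}
 \Omega=\{c-2s_\infty\cdot s'<(1-|x'|)\tan\alpha\}.
\end{equation}

The relation \eqref{parity} passes to $T'$ for spheres that miss $\Lambda$. By Theorem~\ref{boundary}(1), $L(T')$ therefore misses $A\setminus\partial\Omega$. So $L(T')\subset\partial\Omega\cup\{\infty\}$, and $\Omega\ne\emptyset$.

In the case \eqref{cylinder}, $z'$ is bounded on $\spt T'$. If not, translate along $A$ and dilate so as to bring points of $\spt T'$ with $z'\to\infty$ to height $1$. The limit is a nonzero minimizer with limit set in $A\cup\{\infty\}$. By Lemma~\ref{flat}, $j=k-1$ and the limit links the meridians of $A$. This contradicts \eqref{parity}.

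Thus Theorem~\ref{model} applies, and $T'$ is a smooth hypersurface of $\{v'=0\}$. In the coordinates $(s',x',z')$, write $p'=(0,x_0,1)$ and put $\rho_0=(1+|x_0|^2)^{1/2}$. Then $(0,x_0)\in\overline\Omega$ and $V'=(-s_\infty,x_0/\rho_0,1/\rho_0)$. The line through $p'$ in the direction $V'$ meets $\{z'=0\}$ at
\[
 p'-\rho_0V'=(\rho_0s_\infty,0,0).
\]
This point belongs to $\Omega$. For \eqref{cylinder} that is clear. For \eqref{cone}, the condition $(0,x_0)\in\overline\Omega$ gives $c\le\tan\alpha$, and so $c-2\rho_0<\tan\alpha$. By Theorem~\ref{model}, $V'$ is not tangent to $T'$ at $p'$.
\end{proof}

Next we straighten the minimizers away from the core. Let $E(t)$ be the part of $Q\times[0,1]$ where $\rho\le t$. Fix a small $\eps>0$. The constants $C$ below depend only on $\Gamma$ and the handle. Take $a\le a_0$ small, so that $G$ contains the $\eps a$-neighborhood of $\Gamma\cup K$, and so that in $\{z\le2a\}$ all members of $\Sp(\Gamma)$ are graphs with $|u|\le\eps z/2$ and $|\nabla u|\le\eps/2$. For large $m>4/a$, every $T\in\Sp(\Gamma_m)$ has the following properties in $\{z\le a\}$:
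\begin{enumerate}[(i)]
\item $T$ lies over the $\eps a$-neighborhood of $\Gamma\cup K$;
\item outside $E(a/10)$, $T$ coincides with the graph of a normal field $u$, defined on $(\Gamma\times(0,a])\setminus E(a/20)$, with $|u|\le\eps z$ and $|\nabla u|\le\eps$.
\end{enumerate}
Near $S$, these follow from Proposition~\ref{hull} and from Theorem~\ref{boundary}(2), applied away from $K$, where $\Gamma_m=\Gamma$. On the remaining compact region they follow from part (1) and Theorem~\ref{compact}. Together with Claim~\ref{transverse}, they show that $T$ is smooth in $\{z\le a\}$ and lies over $G$ there.

Fix such an $m$. By Theorem~\ref{boundary}(2), there is $b_0<a/2$ such that in $\{z\le2b_0\}$ each $T\in\Sp(\Gamma_m)$ is the graph of a small normal field $u'$ on $\Gamma_m$. Moreover, $u'=o(z)$ and $\nabla u'\to0$ as $z\to0$. So the closure $N_0$ of $\spt T\cap\{z\le a\}$ is a compact $C^1$ submanifold, tangent to $W_m$ along $\Gamma_m$. It is therefore transverse to $\PP$ over $Q$, up to and including $z=0$.

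Replace $u'$ by $\kappa(z)u'$, where $\kappa=0$ for $z\le b_1$, $\kappa=1$ for $z\ge2b_1$, and $|\kappa'|\le2/b_1$. For small $b_1<b_0/2$, this gives a smooth submanifold $N_1$ that is as $C^1$-close to $N_0$ as we wish. Thus $N_1$ is transverse to $\PP$ and satisfies (i) and (ii) with $C\eps$ in place of $\eps$, and now $u=0$ near $z=0$. Given $b\le b_0$, take a diffeomorphism $\lambda:[0,a]\to[b,a]$ that is the identity on $[3b_0/2,a]$. The map
\begin{equation}\label{first}
 (\xi,z)\mapsto\bigl(\tau_{u'(\cdot,\lambda(z))}\,\tau_{\kappa(z)u'(\cdot,z)}^{-1}(\xi),\ \lambda(z)\bigr),
\end{equation}
extended by the identity for $z\ge2b_0$, carries $N_1$ to the part of $T$ in $S\times[b,a]$. It equals $\tau_{T,b}$ at $z=0$ and the identity at $z=a$.

Now let $\zeta$ be a cutoff function on $\Gamma\times[0,a]$ that vanishes in $E(a/8)$, equals $1$ outside $E(a/5)$, and has $|\nabla\zeta|\le C/a$. In $N_1$, replace $u$ by $(1-t\zeta)u$ for $0\le t\le1$. The moving part stays outside $E(a/10)$, so this is an isotopy. It ends at a submanifold $N_2$ that equals $\Gamma\times[0,a]$ outside $E(a/4)$. The modified part is a graph of slope at most $C\eps$, and $\Gamma\times[0,a]$ is uniformly transverse to $\PP$. So $N_2$ is transverse to $\PP$ if $\eps$ is small. By isotopy extension, there is a diffeomorphism of $S\times[0,a]$ that carries $N_2$ to $N_1$, is the identity at $z=0$, and equals $\tau_{T,a}$ at $z=a$.

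\begin{claim}\label{sections}
There is a diffeomorphism of $S\times[0,a]$ that fixes both boundary spheres and carries $W_m\cap\{z\le a\}$ to $N_2$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{sections}]
Put $\sigma=e^\rho s$ and $\omega=(x,z)/\rho$, so that $\omega$ lies in the closed hemisphere $\mathbb S^{k-j}_+$. Then $(\sigma,\omega,\rho,v)$ are coordinates, and $V\sigma=0$, $V\omega=0$. Consider the region $B\times F\subset Q\times[0,a)$, where
\[
 B=\{|\sigma|\le e^{a/2}\}\times\mathbb S^{k-j}_+,\qquad F=\{0<\rho<a,\ |v|<1\}.
\]
The fibers of the projection to $B$ are convex, and their tangent planes are the planes of $\PP$.

Let $X$ be either $N_2$ or $W_m\cap\{z\le a\}$. It avoids $\{\rho=0\}$. By (i), on $X\cap E(a/4)$ we have $|v|\le C\eps a$ and $|s|\le1+C\eps a\le e^{a/4}$. Hence $X\cap E(a/4)\subset B\times F$. At the other points of $X$ over $Q$ we have $v=0$ and $|\sigma|=e^\rho$. It follows that $X\cap(B\times F)$ is compact, and that $X=\Gamma\times[0,a]$ outside $B\times F$.

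By transversality, $X\cap(B\times F)$ is a covering space of the connected set $B$. When $\omega$ is on the equator, the fiber lies in $\{z=0\}$, where $X=\Gamma_m$. This fiber meets $\Gamma_m$ exactly once, since the equation $(1-h_m(\rho))e^{2\rho}=|\sigma|^2$ has exactly one solution $\rho$. So the covering has degree one, and $X\cap(B\times F)$ is the graph of a smooth map $B\to F$.

The maps for the two choices of $X$ agree over the equator. They also agree where $|\sigma|>e^{a/4}$, since both equal $(\log|\sigma|,0)$ there. Linear interpolation between them, followed by isotopy extension, proves the claim.
\end{proof}

Since $W_m$ is a product for $z\ge1/m$, a change of the variable $z$ identifies $W_m$ with $W_m\cap\{z\le a\}$. Composing this with the diffeomorphism of Claim~\ref{sections}, the one carrying $N_2$ to $N_1$, and \eqref{first}, we see that $T$ realizes $W_m$ in $S\times[b,a]$.
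\end{proof}

\section{Properly embedded area-minimizing submanifolds in $\h^n$}

We need the following form of a standard fact of embedded Morse theory.

\begin{lemma}\label{slab}
Let $M$ be properly embedded, and let $c'<c$ be regular values of $z|_M$. Suppose that $Y=M\cap(S\times[c',c])$ contains exactly one critical point, which is nondegenerate and has index $j\le k-1$ for $r$. Let $G\subset S$ be an open set over which $Y$ lies. Then there is a $j$-handle $Q\subset G$ on the slice $M\cap\{z=c\}$ with the following property. For each of its traces $W$, there is a diffeomorphism $S\times[c',c]\to S\times[0,1]$ that carries $Y$ to $W$, is the identity at $z=c$, and at $z=c'$ is the end of an isotopy of $S$ supported in $G$.
\end{lemma}

\begin{proof}
It suffices to treat one trace. By flowing along a vector field that is tangent to $M$, transverse to the levels away from the critical point $p$, and vertical outside $G$, we may make the slab as thin as we wish.

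Near $p$, the projection $\xi|_M$ is an embedding. By the Morse lemma, there is a chart $(\hat s,x,v)$ in $G$ in which $M$ is given near $p$ by $v=0$ and $\ell\,(z(p)-z)=|x|^2-|\hat s|^2$, where $\ell>0$ is a constant. After scaling, the chart contains $\{|\hat s|\le3,\ |x|\le1,\ |v|\le1\}$. Put $t=\eps+\ell\,(z(p)-z)$, and take the slab to be $0\le t\le2\eps$, with $\eps<1/16$ small. Over the chart, $Y$ is given by $v=0$ and $|\hat s|^2=A-t$, where $A=|x|^2+\eps$.

Let $\beta(|x|)$ be nondecreasing, equal to $0$ for $|x|\le1/4$ and to $1$ for $|x|\ge1/2$. Put $s=\hat s/\sqrt{A-\beta t}$. At $t=0$, the chart $(s,x,v)$ is a handle on the slice. In the coordinates $(s,x,v,t)$, the set $Y$ is given by
\[
 v=0,\qquad |s|^2=f:=\frac{A-t}{A-\beta t}.
\]
Where $f<1$, this function is strictly decreasing in $t$ and strictly increasing in $|x|$. So it is admissible as a function of $x$ and of the normalized height $1-t/2\eps$.

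The coordinate field $\partial_t$ is tangent to $Y$ where $|x|\ge1/2$. By a partition of unity, extend it from the box to a field on the slab that has $dt=1$, is tangent to $Y$ outside the box, and is vertical outside $G$. Its flow gives the required diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Clearly (3) implies (2), and (2) implies (1) by Proposition~\ref{necessary}. Suppose that $M$ is in ribbon position. After a small radial perturbation, its critical values are distinct. Assume first that there are infinitely many.

Choose regular heights $c_0>c_1>\cdots$, tending to $0$, such that $M$ misses $\{z\ge c_0\}$ and each $Y_i=M\cap(S\times[c_i,c_{i-1}])$ contains one critical point. Let $M_i\subset S$ be the slice of $M$ at height $c_i$. Choose open sets $G_i$ over which the $Y_i$ lie, and let $Q_i\subset G_i$ be the handles given by Lemma~\ref{slab}.

We construct diffeomorphisms $\varphi_i$ of $S$, submanifolds $\Gamma^i=\varphi_i(M_i)$, heights $a_i\downarrow0$, and open neighborhoods $\UU_i$ of $\Sp(\Gamma^i)$ in $\MM$. The tubular neighborhood of $\Gamma^i$ is always taken inside $\varphi_i(G_{i+1})$. The height $a_i$ is always taken small enough for Theorem~\ref{handle} to apply to the handle $\varphi_i(Q_{i+1})$ and the open set $\varphi_i(G_{i+1})$.

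Let $\varphi_0$ be the identity, so that $\Gamma^0=\emptyset$ and $\Sp(\Gamma^0)=\{0\}$. Let $\UU_0$ consist of the minimizers whose supports miss $\{z\ge a_0\}$.

Suppose that stage $i-1$ is complete. Apply Theorem~\ref{handle} to $\varphi_{i-1}(Q_i)$, with $a=a_{i-1}$ and with $m$ so large that $\Sp(\Gamma_m)\subset\UU_{i-1}$. Put $\Gamma^i=\Gamma_m$ and $W^i=W_m$. Lemma~\ref{slab}, followed by $\varphi_{i-1}\times\mathrm{id}$, gives a diffeomorphism
\[
 \Xi_i:\bigl(S\times[c_i,c_{i-1}],\,Y_i\bigr)\to\bigl(S\times[0,1],\,W^i\bigr)
\]
that equals $\varphi_{i-1}$ at height $c_{i-1}$. Let $\varphi_i$ be its restriction at height $c_i$. If $a_i<a_{i-1}/2$ is small enough, every $T\in\Sp(\Gamma^i)$ satisfies:
\begin{quote}
($*_i$)\quad $T$ realizes $W^i$ in the shell $S\times[a_i,a_{i-1}]$, and in this shell it lies over $\varphi_{i-1}(G_i)$.
\end{quote}
This is an open condition, and $\Sp(\Gamma^i)$ is compact. So we can choose $\UU_i$ such that $\overline{\UU_i}\subset\UU_{i-1}$ and all members of $\UU_i$ satisfy ($*_i$).

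The compact sets $\overline{\UU_i}$ are nested, and they are nonempty by Theorem~\ref{existence}. Let $N$ be a common element. It lies in every $\UU_i$, so it is a smooth, properly embedded, area-minimizing submanifold.

\smallskip
\noindent$\bullet$ {\em $N$ is isotopic to $M$.} Compose $\Xi_i$ with the diffeomorphism provided by ($*_i$). This maps the $i$th shell of $M$ to the $i$th shell of $N$. On their common sphere, the $i$th and $(i+1)$st maps both equal $\tau_{N,a_i}\circ\varphi_i$. The first map extends radially over the central ball. After adjustment in collars, these maps form an orientation-preserving diffeomorphism of $\h^n$ that carries $M$ to $N$.

\smallskip
\noindent$\bullet$ {\em The limit sets.} Suppose that $M$ is connected and that its ends have disjoint limit sets. For each $i$, the set $M\cap\{z\le c_i\}$ has finitely many components $Z$. Since $L(Z)$ is the union of the limit sets of the ends in $Z$, the compact sets $L(Z)$ are disjoint. Choose open neighborhoods $O_{i,Z}$ of them with disjoint closures. Then choose $i'>i$ such that each $Z\cap\{z\le c_{i'}\}$ lies over $O_{i,Z}$. We may take $G_l\subset\bigcup_ZO_{i,Z}$ whenever $l>i'$, since for each $l$ this imposes finitely many conditions.

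The map $\varphi_{l-1}^{-1}\varphi_l$ is the end of an isotopy supported in $G_l$. Hence $O'_{i,Z}=\varphi_l(O_{i,Z})$ is independent of $l\ge i'$. By ($*_l$), each component of $N\cap\{z\le a_{i'}\}$ lies over a single set $O'_{i,Z}$. The component reaches height $a_{i'}$, where the correspondence with $M$ is $\tau_{N,a_{i'}}\circ\varphi_{i'}$. So $Z$ is the component containing the corresponding part of $M$. Thus an end of $M$ in $Z$ corresponds to an end of $N$ with limit set in $\overline{O'_{i,Z}}$. Any two ends lie in different components $Z$ for some $i$, so their limit sets are disjoint.

\smallskip
If there are only $l$ critical points, stop at stage $l$ and take any $N\in\Sp(\Gamma^l)$. Then $M$ is a product below $c_l$. By Theorem~\ref{boundary}, $N$ is a graph over $\Gamma^l$ below $a_l$, provided $a_l$ is small. So $N$ is again isotopic to $M$. The limit sets of its ends are the components of $\Gamma^l$.
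\end{proof}

\begin{remark}\label{finite}
When there are finitely many critical points, the proof gives more. There is a smooth $\Gamma\subset S$, isotopic to the intersection of $M$ with a large sphere, such that {\em every} minimizer spanning $\Gamma$ is smooth, is isotopic to $M$, and is $C^1$ up to its boundary $\Gamma$.
\end{remark}

\subsection{Codimension at least three}
For compact manifolds, cancellation of handles in codimension at least three goes back to Rourke \cite{Ro}. We give a direct argument that removes infinitely many maxima at once.

\begin{proposition}\label{codim}
If $n-k\ge3$, every properly embedded $k$-dimensional submanifold $M\subset\h^n$ without compact components is ribbon.
\end{proposition}

\begin{proof}
Choose $o\notin M$ so that $f=r|_M$ is Morse. For each local maximum $p$, choose an embedded arc $\gamma_p:[-1,1]\to M$ with $\gamma_p(0)=p$ and $f(\gamma_p(1))>f(p)+6$. For each regular value $c$, the set $\{f>c\}$ has only finitely many bounded components. So the arcs can be chosen to form a locally finite family.

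Keeping $f$ fixed, make a generic perturbation of $\xi|_M$, small in the strong topology. This preserves the isotopy class of $M$. Since $k+1<n-1$, transversality gives the following: at each point $q$ of each arc, $\xi|_M$ is an immersion, and $\xi(q')\ne\xi(q)$ for all other $q'\in M$.

\begin{claim}\label{boxes}
There are a locally finite family of compact domains $D_p\subset\h^n\setminus\{o\}$, with $p\in D_p$, and smooth functions $g_p$ on $D_p$, such that:
\begin{enumerate}[\rm (a)]
\item $\partial_rg_p>0$, and $g_p|_M$ has no critical points;
\item $g_p<r-1$ on $\partial D_p$, and $g_p(p)>r(p)+1$.
\end{enumerate}
\end{claim}

To prove the claim, take coordinates $(t,x)$ on $M$ near $\gamma_p$, with $\gamma_p=\{x=0\}$. Extend $\xi(t,x)$ to a local diffeomorphism $\xi(t,x,v)$ into $S$. In the polar coordinates $(\xi,r)$, consider the map
\[
 (t,x,v,u)\mapsto\bigl(\xi(t,x,v),\,f(t,x)+u\bigr).
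\]
By our general position, for small $\delta$ it embeds the box
\[
 |t|\le1,\qquad |(x,v)|\le\delta,\qquad -\delta\le u\le f(p)+5,
\]
and the image $D_p$ meets $M$ exactly in $\{u=0,\ v=0\}$. On $D_p$ we have $r\ge\min_{\gamma_p}f-1$, so the family is locally finite. Put
\[
 g_p=g(t)+\kappa(u)-(f(p)+6)\,\delta^{-2}|(x,v)|^2.
\]
Here $g'>0$, and $g$ takes the values $-3$, $f(p)+2$, $f(p)+3$ at $t=-1,0,1$. Also $\kappa'>0$, $\kappa<1$, $\kappa(0)=0$ and $\kappa(-\delta)=-f(p)-5$. Then (a) is clear, and so is the second part of (b). On the faces $t=1$ and $u=f(p)+5$ we have $g_p<f(p)+4<r-1$. On the other faces, $g_p\le-2$. This proves the claim.

\smallskip
Let $g_\nu$ range over the functions $g_p$ and the function $r$. Call $g_\nu$ {\em active} at a point if it is defined there and is within $1$ of the largest of these functions. By Claim~\ref{boxes}, the only critical points of $g_\nu|_M$ at which $g_\nu$ is active are critical points of $f$ that are not maxima. Give $M$ a metric in which $\Delta f>0$ at those points.

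For each $c$, the points of $M$ at which some $g_\nu\le c$ is active form a compact set, and only finitely many $\nu$ are involved. So there is a smooth function $\chi$, with $\chi'\ge1$ and with $\chi''/\chi'$ growing fast enough, such that
\[
 \Delta(\chi\circ g_\nu)=\chi'\,\Delta g_\nu+\chi''|\nabla g_\nu|^2>0
\]
at every point of $M$ where $g_\nu$ is active.

Let $\max_\eta$ be the regularized maximum \cite[Lemma I.5.18]{De}, with $\eta=1/4$. It is smooth, convex and nondecreasing, it is at least the maximum, and its partial derivatives sum to $1$. Variables that are $2\eta$ below the maximum may be omitted from it. Define $R$ by
\[
 \chi\circ R=\max\nolimits_\eta\{\chi\circ g_\nu\}.
\]
Then $R$ is smooth away from $o$, $\partial_rR>0$, $R\ge r$, and $R=r$ near $o$. So $(\xi,r)\mapsto(\xi,R)$ is an orientation-preserving diffeomorphism of $\h^n$. The function $\chi\circ R$ is strictly subharmonic on $M$. This property survives a small perturbation that makes $R|_M$ Morse, and it excludes local maxima. The image of $M$ is then in ribbon position.
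\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The first assertion follows from Proposition~\ref{codim} and Theorem~\ref{A}.

For the second, let $M$ be in ribbon position. A critical point of index $j$ adds a handle of index $j+n-k-1\le n-2$ to the exterior of $M$ \cite[Proposition 6.2.1]{GS}. So the part of the exterior in a ball is obtained from its boundary by attaching handles of index at least $2$. Consequently, every loop in $\h^n\setminus M$ can be freely homotoped there into the union of any given neighborhood of $M$ and any given neighborhood of infinity.

Let $J\cong\R^{n-2}$ be obtained from the $(n-3)$-fold spun trefoil in $\mathbb S^n$ by moving one of its points to infinity. The knot group maps onto the symmetric group $\mathfrak S_3$, and the image of the peripheral subgroup has order $2$. A loop representing a $3$-cycle therefore cannot be homotoped into the peripheral region. So neither $J$ (for $n\ge4$) nor the boundary of a tubular neighborhood of $J$ (for $n\ge3$) is ribbon.
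\end{proof}

\subsection{Arbitrary open manifolds}
The next argument adapts Hirsch's method for embedding open manifolds in $\R^{2k-1}$ \cite{Hi1}.

\begin{proof}[Proof of Theorem~\ref{C}]
Let $M$ be a connected open $k$-manifold, and let $n=2k$. By Whitney's theorem and Proposition~\ref{codim}, there is a proper Morse function $f:M\to[1,\infty)$ with distinct critical values and no local maxima. Exhaust $M$ by regular sublevel sets $\emptyset=M_0\subset M_1\subset\cdots$ such that each $Y_i=M_i\setminus\Int M_{i-1}$ contains at most one critical point.

We construct a map $\xi:M\to S=\mathbb S^{2k-1}$ that embeds a neighborhood of each $Y_i$. We also construct a $(k-2)$-connected open set $O_Z\subset S$ for each component $Z$ of each $M\setminus\Int M_i$. For fixed $i$, these sets will have disjoint closures. They will be nested as the components are, and $\xi(Z)\subset O_Z$. We begin with $O_M=S$.

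Suppose that $\xi$ is defined near $M_i$, with $\xi(\partial Z)\subset O_Z$ for each $Z$. The region $Y_{i+1}$ is a regular neighborhood of $\partial M_i\cup D$, where $D$ is empty or is a disk of dimension $j\le k-1$ in some $Z$. Since $O_Z$ is $(k-2)$-connected, $\xi$ extends to a map of $D$ into $O_Z$. Both $2j$ and $j+k-1$ are less than $2k-1$, so by general position we may assume that $\xi$ embeds $\partial M_i\cup D$.

The normal $(k-j)$-frame given near $\partial D$ extends over $D$, because the Stiefel manifold of $(k-j)$-frames in $\R^{2k-1-j}$ is $(k-2)$-connected. So $\xi$ extends to an embedding of a small neighborhood of $\partial M_i\cup D$. Compressing $Y_{i+1}$ into that neighborhood, by an embedding that is the identity near $\partial M_i$, defines $\xi$ near $M_{i+1}$.

Now let $Z'\subset Z$ be a component of $M\setminus\Int M_{i+1}$. Triangulate $\partial Z'$ and attach a cone to its $(k-2)$-skeleton. The result is a $(k-2)$-connected complex of dimension $k-1$, and $\xi|_{\partial Z'}$ extends to a map of this complex into $O_Z$. By general position, the complexes for the various $Z'$ embed disjointly. Let the $O_{Z'}$ be small open regular neighborhoods of them. This completes the induction.

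In polar coordinates, $(\xi,f)$ is a proper embedding of $M$ in $\h^{2k}$ in ribbon position. The limit set of an end in $Z$ lies in $\overline{O_Z}$, so distinct ends have disjoint limit sets. Theorem~\ref{A} now gives the first assertion.

Finally, let $k$ be a power of $2$, and let $M$ be $\R P^k$ minus a point. Its normal Stiefel--Whitney class $\overline w_{k-1}$ is nonzero. For a proper embedding in $\R^{2k-1}$, this class would be the mod $2$ Euler class of the normal bundle. It would then be the restriction of a class on $\R^{2k-1}$, and so would vanish. Thus $M$ has no proper embedding at all in $\h^{2k-1}$.
\end{proof}

\begin{remark}
If an open $k$-manifold $M$ has an embedding $\xi$ in $\mathbb S^{n-1}$, not necessarily proper, then $(\xi,f)$ is already in ribbon position in $\h^n$. So every open subset of $\R^k$ is diffeomorphic to a properly embedded area-minimizing hypersurface of $\h^{k+1}$. Examples are the Whitehead manifold in $\h^4$ and the small exotic $\R^4$'s in $\h^5$.
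\end{remark}

\end{document}
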